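# The fundamental group scheme over a regular base, and purity for $p$-divisible groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Call a regular local ring $(R,\mathfrak m)$ of residue characteristic $p>0$ *critical* if $p\mathfrak m\subset\mathfrak m^{[p]}$. We prove that the fundamental group scheme exists for all smooth families over all étale neighbourhoods in a regular scheme $S$ if and only if $S$ has no critical point of codimension at least three. The main tool is a solution, in every dimension, of the purity problem for abelian schemes and $p$-divisible groups: for $R$ henselian of dimension at least two, they all extend from the punctured spectrum if and only if $R$ is not critical. We also give an integral projective flat $\mathbb Z$-scheme with no fundamental group scheme, answering a question of Antei, Emsalem and Gasbarri.

## 1. Introduction

Let $S$ be a noetherian scheme and $X$ an $S$-scheme with a section $x$. A *fundamental group scheme* of $(X/S,x)$ is a cofiltered limit $\Pi$ of finite flat $S$-group schemes, together with bijections
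$$\operatorname{Hom}_S(\Pi,G)\;\simeq\;\{G\text{-torsors on }X\text{ pointed above }x\}/\cong$$
that are natural in the finite flat $S$-group $G$. It exists whenever the category $\mathcal P(X)$ of pointed torsors under finite flat $S$-groups is cofiltered.

### Previous results

Nori [No] proved existence for reduced connected schemes over a field. Gasbarri [Ga] claimed it for integral flat schemes over a Dedekind scheme, but the proof had a gap. Antei, Emsalem and Gasbarri [AEG] proved existence over a Dedekind scheme when $X$ is normal or has reduced fibres. They left open both Gasbarri's claim and the general existence question. I know of no general existence theorem, and no smooth counterexample, over bases of dimension greater than one.

The existence question turns out to be governed by a purity problem. Let $R$ be regular local of dimension $d\ge2$ and mixed characteristic $(0,p)$, with regular parameters $x_1,\dots,x_d$. Does every abelian scheme, or $p$-divisible group, on the punctured spectrum extend to $R$? This was claimed in [FC] and disproved by Raynaud and Gabber. The best sufficient condition I know of is
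$$p\notin(x_1^p,\dots,x_d^p)+\mathfrak m^{2p-2}.\tag{1}$$
It is due to Vasiu and Zink [VZ] for abelian schemes and for $d=2$, and to Gabber and Vasiu [GV] for $p$-divisible groups in all dimensions. The paper [GV] also reports that (1) is necessary for henselian rings of dimension two. Recently, [Og, Cor. F] used prismatic Dieudonné theory to give a criterion for extending an individual $p$-divisible group.

### New results

For an ideal $I$, let $I^{[p]}$ be the ideal generated by the $p$-th powers of its elements. A regular local ring of residue characteristic $p>0$ is **critical** if $p\mathfrak m\subset\mathfrak m^{[p]}$. Equivalently (§3),
$$p\in\bigl(x_1^p,\dots,x_d^p,\,(x_1\cdots x_d)^{p-1}\bigr).\tag{2}$$
A point of a regular scheme is critical if its local ring is. Points of residue characteristic zero are never critical.

**Theorem A.** *For a regular noetherian scheme $S$, the following are equivalent.*

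(a) *$S$ has no critical point of codimension $\ge3$.*

(b) *For every connected $S'$ étale of finite type over $S$, every connected regular pointed $S'$-scheme that is flat of finite type has a fundamental group scheme.*

(c) *For every such $S'$, every smooth projective pointed $S'$-scheme with geometrically connected fibres of dimension two has a fundamental group scheme.*

**Theorem B.** *Let $R$ be a henselian regular local ring of dimension $d\ge2$ and residue characteristic $p>0$, with punctured spectrum $U$. The following are equivalent.*

(i) *$R$ is not critical.*

(ii) *Every $p$-divisible group over $U$ extends to $R$.*

(iii) *Every abelian scheme over $U$ extends to $R$.*

*If $d\ge3$, they are also equivalent to:*

(iv) *Every commutative finite flat group scheme over $U$ extends to $R$.*

*Condition (i) implies the others even if $R$ is not henselian.*

**Theorem C.** *There is an integral projective flat pointed $\mathbb Z$-scheme, with generic fibre $\mathbb P^1_{\mathbb Q}$, that has no fundamental group scheme.*

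Condition (2) is easy to test. If $p$ is a unit times $x_1^{e_1}\cdots x_d^{e_d}$, then $R$ is critical exactly when some $e_i\ge p$ or all $e_i\ge p-1$. This gives the following examples.

* Condition (b) holds over every regular scheme of dimension $\le2$, and over every smooth $\mathbb Z$-scheme of any dimension.
* For a regular $\mathbb F_p$-scheme, (b) holds if and only if $\dim S\le2$.
* Let $S$ be smooth over a $p$-adic discrete valuation ring of ramification index $e$, with special fibre of dimension $\ge2$. Then (b) holds if and only if $e\le p-1$.
* For odd $p$, purity holds for all semistable rings, where $p=x_1\cdots x_m$. Condition (1) covers only $m\le2p-3$.

### Method

We attach a Breuil–Kisin module to a commutative group on $U$ and show that its higher Ext modules vanish. The vanishing argument builds on the annihilator argument of [VZ, §3]; the colon ideal involved is that of Fedder's criterion [Fe].

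To treat noncommutative groups we use Jacobians of Godeaux–Serre curves, as in Raynaud's embedding theorem [BBM, 3.1.1]. The additional point is that the torsor over a *generic* such curve is regular away from the base point.

For the converse statements, we extend the Raynaud–Gabber example to all critical rings and combine it with a gerbe on a K3 surface.

## 2. Results used

An open subset is *big* if its complement has codimension $\ge2$.

**(H) Hartogs.** Let $j:U\to S$ be a big open subset of a regular scheme, and let $T$ be flat over $S$. Restriction from finite flat $T$-schemes to $T_U$-schemes is fully faithful. A finite flat $U$-group $H$ extends to $S$ if and only if the reflexive sheaf $j_*\mathcal O_H$ is locally free. This is automatic in codimension $\le2$, and can be checked after faithfully flat base change.

**(MB) Purity for torsors** ([MB, Lemme 2]; see [Ma]). Let $G$ be a finite flat group over a regular scheme. Restriction of $G$-torsors to a big open subset is an equivalence of categories.

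**(CS) Purity for flat cohomology** ([CS, Thm. 1.1]). Let $T$ be a noetherian scheme whose local rings are complete intersections, $Z\subset T$ a closed subset of codimension $\ge3$, and $G$ a commutative finite flat group. Then $H^i(T,G)\to H^i(T\setminus Z,G)$ is bijective for $i=1$ and injective for $i=2$. This applies when $T$ is a torsor under a finite flat group over a regular scheme, since such torsors are syntomic.

**Dieudonné theory.** Let $(\mathfrak B,(E))$ be a bounded $p$-torsion-free prism with Frobenius $\sigma$. A *BK module* is a finitely presented $\mathfrak B$-module $M$ of projective dimension $\le1$, killed by a power of $p$, with maps
$$\varphi:\sigma^*M\to M,\qquad\psi:M\to\sigma^*M,\qquad\varphi\psi=E,\quad\psi\varphi=E.\tag{3}$$

**(D1)** There is a contravariant functor $G\mapsto M(G)$ from commutative finite flat $p$-groups over $\mathfrak B/E$ to BK modules. It is compatible with base change of such prisms, and $M(\mathbb Z/p^n)=(\mathfrak B/p^n,1,E)$. See [ALB, §§4.5–4.7, 5.1], or [MM, §1.3] for the covariant form.

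**(D2)** If the prism is perfect, this functor is an anti-equivalence [ALB, §5.1].

A *standard presentation* of a complete regular local ring with algebraically closed residue field $k$ of characteristic $p$ is
$$R=\mathfrak S/(E),\qquad\mathfrak S=W(k)[[T_1,\dots,T_d]],$$
where the $T_i$ map to regular parameters and $E$ has constant term $p$. We put
$$\sigma(T_i)=T_i^p,\qquad A=\mathfrak S/p,\qquad h=E\bmod p,\qquad\mathfrak r=(T_1,\dots,T_d)A.$$
The map $\sigma$ is finite and faithfully flat, and $(\mathfrak S,(E))$ is a prism.

**(D3)** For a standard presentation in mixed characteristic, commutative finite flat $p$-groups over $R$ are anti-equivalent to BK modules over $\mathfrak S$, with $\mathbb Z/p$ corresponding to $(A,1,h)$. Let $\kappa$ be the perfect closure of the residue field at a point of characteristic $p$. The Dieudonné module of the fibre over $\kappa$ is naturally $M\otimes W(\kappa)$, up to a Frobenius twist. This is Lau's classification together with its crystalline compatibility [La]; see also [VZ, §2].

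**(Q) The Godeaux–Serre quotient.** Let $Q$ be a finite flat group over a noetherian local ring. Let $\mathbb P$ be the space of lines in the sum of $m\ge3$ copies of the regular representation $\mathcal O_Q^\vee$. The quotient $Z=\mathbb P/Q$ is projective, and $\mathbb P\to Z$ is finite and surjective. The free locus is a $Q$-torsor over an open subscheme $Z^\circ$ [SGA3, V.4.1], which is therefore smooth.

The line through $1\in\mathcal O_Q^\vee$ has trivial stabilizer. Hence the non-free locus is contained in the projectivization of a product of $m$ proper closed cones. So $Z\setminus Z^\circ$ has codimension $\ge m$ in each fibre. The line through $(1,\dots,1)$ is a section of the free locus.

## 3. Critical rings

Write $(x^p)=(x_1^p,\dots,x_d^p)$. We have $(x^p)\subset\mathfrak m^{[p]}\subset(x^p)+p\mathfrak m^2$. By Nakayama's lemma, $R$ is critical if and only if $p\in((x^p):\mathfrak m)$. This colon ideal is the ideal in (2).

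Criticality is therefore unchanged by a flat local extension $R\to R'$ with $\mathfrak mR'=\mathfrak m'$. Every $R$ has such an extension that admits a standard presentation.

Suppose $d\ge2$ and $R$ is not critical. Then, in such a presentation,
$$h\notin(\mathfrak r^{[p]}:\mathfrak r).\tag{4}$$
Otherwise $E=ap+b$ with $b\in(T_1^p,\dots,T_d^p,\prod T_i^{p-1})$. Comparing constant terms shows that $a$ is a unit, which gives (2).

**Lemma 3.1.** *Assume (4). An $\mathfrak S$-module $C$ of finite length with maps as in (3) is zero.*

*Proof.* By Nakayama's lemma we may replace $C$ by $C/p$. Suppose $C\neq0$ and let $J=\operatorname{Ann}_AC$. Flatness of Frobenius gives $\operatorname{Ann}_A\sigma^*C=J^{[p]}$. Multiplication by $h$ on $\sigma^*C$ factors through $C$, so $hJ\subset J^{[p]}$.

Since $J$ is $\mathfrak r$-primary, $\mathfrak r=(J:y)$ for some $y$. Then $h\mathfrak ry^p\subset hJ\subset J^{[p]}$. By flatness again,
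$$h\mathfrak r\subset(J^{[p]}:y^p)=\mathfrak r^{[p]}.$$
This contradicts (4). ∎

**Lemma 3.2.** *Let $R$ be regular local of dimension $\ge3$ and residue characteristic $p$. If $\operatorname{Spec}R$ has no critical point of codimension $\ge3$, then neither does any smooth $R$-scheme.*

*Proof.* Let $\mathfrak q\ni p$ be a prime of $R$, and let $x_1,\dots,x_c\in\mathfrak q$ be regular parameters of $R_{\mathfrak q}$. We first show that
$$p\notin(x^p)R_{\mathfrak q}.\tag{5}$$
Suppose not. Take an extension $R\to\mathfrak S/E$ as above, and a prime $\mathfrak P\ni E$ of $\mathfrak S$ lying over $\mathfrak q$. In $\mathfrak S_{\mathfrak P}$ we can write $p=aE+\sum b_i\tilde x_i^{\,p}$ with $\tilde x_i\in\mathfrak P$. As $A$ is regular, $p\notin\mathfrak P^2\mathfrak S_{\mathfrak P}$, so $a$ is a unit. Thus $h\in\mathfrak p^{[p]}A_{\mathfrak p}$, where $\mathfrak p=\mathfrak P/p$. The ideal $\mathfrak p^{[p]}$ is $\mathfrak p$-primary because Frobenius is flat. Hence $h\in\mathfrak p^{[p]}\subset\mathfrak r^{[p]}$, contrary to (4).

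Now let $z$ be a critical point of a smooth $R$-scheme, lying over $\mathfrak q$. Complete the $x_i$ to regular parameters at $z$ by lifting regular parameters $y_1,\dots,y_r$ of the fibre. If $r>0$, then (2) gives $p\in(x^p,y)$. Since $\mathcal O_z/(y)$ is faithfully flat over $R_{\mathfrak q}$, this contradicts (5). So $r=0$. Then $\mathfrak q$ is critical and has the same codimension as $z$, which is therefore at most $2$. ∎

## 4. Purity

**Proposition 4.1.** *Let $R$ be a non-critical regular local ring of dimension $d\ge3$ and residue characteristic $p$. Every commutative finite flat group $G$ over its punctured spectrum $U$ extends to $R$.*

*Proof.* The prime-to-$p$ part is étale and extends by Zariski–Nagata purity. So assume that $p^n$ kills $G$. By (H), we may assume that $R$ has a standard presentation. Then (4) holds; in particular $h\ne0$.

For a squarefree monomial $f$ in the $T_i$, including $f=1$, let $\mathfrak S_f$ be the $(p,E)$-completion of $\mathfrak S[1/f]$, and put $R_f=\mathfrak S_f/E$. The perfection of the prism $(\mathfrak S_f,(E))$ corresponds to a $p$-torsion-free perfectoid ring $P_f$. Its tilt $P_f^\flat$ is the $h$-completed perfection of $\mathfrak S_f/p$. For every $m$,
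$$R/p^m\to P_1/p^m\ \text{ is faithfully flat},\qquad P_f/p^m=(P_1/p^m)[1/f].\tag{6}$$
For $f\ne1$, the scheme $\operatorname{Spec}R_f$ maps to $U$. So (D1) gives BK modules $M_f=M(G_{R_f})$, compatible as $f$ varies.

*Step 1: the generic fibre.* Consider finite modules $N$ over $\mathfrak S_f[1/E]/p^n$ with an isomorphism $\varphi:\sigma^*N\simeq N$. They are anti-equivalent to commutative finite étale groups over $P_f[1/p]$ killed by $p^n$. The group attached to $N$ has points
$$L\longmapsto\operatorname{Hom}_\varphi(N,W_n(L^\flat))$$
on finite étale $P_f[1/p]$-algebras $L$. This is the standard equivalence obtained from Katz's correspondence [Ka, 4.1.1], invariance of finite étale covers under completed perfection, and tilting; compare [BS, §3]. It is compatible with change of $f$.

Since $\operatorname{Spec}R[1/p]\subset U$, the group $G$ determines such a module $N$ for $f=1$. We claim that there are compatible isomorphisms
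$$M_f[1/E]\simeq N\otimes_{\mathfrak S}\mathfrak S_f\qquad(f\ne1).\tag{7}$$
Let $L$ be finite étale over $P_f[1/p]$. By almost purity, its ring $L^\circ$ of power-bounded elements is perfectoid. It is also integrally closed in $L$. Therefore (D1) and (D2) give
$$G(L)=G(L^\circ)=\operatorname{Hom}(\mathbb Z/p^n,G_{L^\circ})=\operatorname{Hom}_\varphi(M_f,W_n(L^{\flat\circ})).$$
Here compatibility with $\psi$ follows from compatibility with $\varphi$.

The image of a $\varphi$-equivariant map $M_f\to W_n(L^\flat)$ is finitely generated, hence bounded, and it is stable under Frobenius. So all its Witt coordinates are power-bounded. Thus $G(L)=\operatorname{Hom}_\varphi(M_f[1/E],W_n(L^\flat))$, naturally in $L$ and $f$. This proves (7).

*Step 2: gluing.* By (7) and formal gluing along $E$ [SP, Tag 05E5], the modules $M_f$ and $N[1/f]$ come from a finite module over $\mathfrak S[1/f]/p^n$. These modules form a coherent sheaf $\mathcal M$ on the punctured spectrum $\mathfrak U$ of $\mathfrak S/p^n$. The maps (3) glue too, with $\psi=E\varphi^{-1}$ on $N$.

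Every stalk of $\mathcal M$ has projective dimension $\le1$ over the corresponding local ring of $\mathfrak S$. Along $V(E)$, this follows from the same property of $M_f$ and flatness of completion. Elsewhere it holds because the modules $p^iN/p^{i+1}N$ are locally free over $A[1/h]$.

*Step 3: extending the module.* Put $M=\Gamma(\mathfrak U,\mathcal M)$. The only possible associated point of $\mathcal M$ is $(p)$, and $\dim A\ge2$. So $M$ is finitely generated. As $\sigma$ is flat, $M$ inherits maps (3).

For $i\ge2$, the module $C^i=\operatorname{Ext}^i_{\mathfrak S}(M,\mathfrak S)$ has finite length by Step 2. Flatness gives $\operatorname{Ext}^i_{\mathfrak S}(\sigma^*M,\mathfrak S)=\sigma^*C^i$, so $C^i$ also carries maps (3). By Lemma 3.1, $C^i=0$. Hence $M$ has projective dimension $\le1$, and is a BK module.

*Step 4: extending the group.* The module $M$ is the cokernel of a square matrix whose determinant divides a power of $p$. So $M\otimes W(P_1^\flat)$ is again a BK module. By (D2) it defines a finite flat group $G'$ over $P_1$. Since $M\otimes\mathfrak S_f=M_f$, (D2) also gives compatible isomorphisms $G'_{P_f}\simeq G_{P_f}$ for $f\ne1$. By (6), the groups $G'$ and $G$ agree over $U\times_R P_1/p^m$, compatibly in $m$.

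Let $V=\mathcal O_G$ and $V_m=\Gamma(U,V/p^m)$. The ring $R/p^m$ has depth $\ge2$. Flat base change therefore gives
$$V_m\otimes_{R/p^m}P_1/p^m\simeq\mathcal O(G')/p^m.$$
By faithful flatness, $V_m$ is finite free over $R/p^m$ and $V_{m+1}/p^m=V_m$. Now consider the exact sequences
$$0\to\Gamma(U,V)/p^m\to V_m\to H^1(U,V)[p^m]\to0.$$
The module $H^1(U,V)$ has finite length because $d\ge3$. The transition maps on the right are multiplication by $p$, so the inverse limit of the right-hand terms is zero. Hence $\Gamma(U,V)=\varprojlim V_m$ is free, and $G$ extends by (H). ∎

**Corollary 4.2.** *Let $S$ be regular noetherian with no critical point of codimension $\ge3$. Every commutative finite flat group over a big open subset extends to $S$.*

*Proof.* A generic point of the non-free locus of $j_*\mathcal O_G$ would have codimension $\ge3$. Proposition 4.1 excludes such a point in positive residue characteristic, and Zariski–Nagata purity excludes it in residue characteristic zero. ∎

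**Proof that (i) implies (ii)–(iv) in Theorem B.** For $d=2$, this is [VZ, Thm. 3], by (4). Let $d\ge3$. Proposition 4.1 gives (iv).

We show that (iv) implies (ii), without using (i). Extend the truncations of a $p$-divisible group on $U$ to finite flat groups $G_n$ over $R$. The maps between them extend by (H). By (CS), the $G_m$-torsor $G_{m+n,U}\to G_{n,U}$ extends to a torsor over $G_n$. By (H), that torsor is $G_{m+n}\to G_n$. So the sequences $0\to G_m\to G_{m+n}\to G_n\to0$ are exact, which proves (ii).

For (iii) we follow the classical argument of [FC, V.6]. Let $\mathcal B$ be an abelian scheme on $U$; it is polarizable because $U$ is normal. Homomorphisms of abelian schemes extend from dense open subsets of normal bases. So by Zarhin's trick we may assume that $\mathcal B$ is principally polarized.

Fix a prime $\ell\ge3$ different from $p$. All the groups $\mathcal B[\ell^i]$ extend to finite étale groups. After a finite étale Galois cover $S'$ of $\operatorname{Spec}R$, we get a map from $U_{S'}$ to the Siegel moduli scheme $\mathcal A_{g,\ell}$. Let $\Delta\subset S'\times\mathcal A_{g,\ell}$ be the closure of its graph. It is proper over $S'$ by the Néron–Ogg–Shafarevich criterion.

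We claim that $\Delta\to S'$ is finite. To check this we may complete $S'$ at a closed point and normalize $\Delta$. By (i), the generic characteristic is zero. By (ii) and Tate's full faithfulness theorem, the $p$-divisible group of the universal family on $\Delta$ is then pulled back from $S'$. So the Hodge line bundle is trivial on the closed fibre of $\Delta$. It is also ample there [FC, V.2], so that fibre is finite.

Thus $\Delta\to S'$ is finite and birational, hence an isomorphism. The resulting polarized abelian scheme over $S'$ descends to $R$. ∎

## 5. Existence of the fundamental group scheme

Over a Dedekind scheme, the closure of a generic subgroup of a finite flat group is flat. The next theorem replaces that fact in higher dimension. The extension it provides need not be a closed subgroup of $G$.

**Theorem 5.1.** *Let $S$ be regular, connected and noetherian, with generic point $\eta$ and no critical point of codimension $\ge3$. Let $G$ be a finite flat $S$-group and $H_\eta\subset G_\eta$ a subgroup scheme. Let $U$ be a big open subset over which the schematic closure $H$ of $H_\eta$ is flat. Then the $U$-group $H$ extends to a finite flat $S$-group.*

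Such a $U$ always exists. We first treat normal subgroups with commutative quotient.

**Lemma 5.2.** *Let $S=\operatorname{Spec}R$ satisfy the hypotheses of Lemma 3.2. Let $Q$ be a finite flat $S$-group, $U\subset S$ a big open subset, and $H\subset Q_U$ a finite flat normal subgroup. If $B=Q_U/H$ is commutative, then $H$ extends to $S$.*

*Proof. Step 1: a generic curve.* Take $\mathbb P=\mathbb P^e_R\to Z\subset\mathbb P^N_R$ as in (Q). Let $z\in Z^\circ(R)$ be the image of $(1,\dots,1)$. Cut $Z$ by $e-1$ quadrics through $z$ whose coefficients are independent indeterminates $t$, working over the local ring $R(t)=R[t]_{\mathfrak m[t]}$. Call the result $X$, and let $Y$ be its inverse image in $\mathbb P$.

The quadrics through $z$ separate points and tangent vectors away from $z$, and have arbitrary linear terms at $z$. By Bertini's theorem, the closed fibre of $X$ is a smooth curve contained in $Z^\circ$. By properness, $X$ is a smooth projective curve contained in $Z^\circ$. It has the section $z$, and $Y\to X$ is a pointed $Q$-torsor. We need two properties of $Y$.

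1. Its fibres are complete intersection curves in projective space, so their global functions are constant. Hence the global functions on $Y$ are constant after any base change, and $X$ has geometrically connected fibres.
2. Put $X^*=X\setminus z$ and $Y^*=Y|_{X^*}$. Then $Y^*$ is regular. Indeed, over the complement in $\mathbb P$ of the inverse image of $z$, the universal intersection is a vector bundle. The scheme $Y^*$ is a localization of its total space.

By Lemma 3.2 and (H), we may replace $R$ by $R(t)$.

*Step 2: the Jacobian.* For a commutative finite flat group $C$, pointed $C$-torsors on $X$ correspond to homomorphisms $C^\vee\to\operatorname{Pic}_{X/S}$, compatibly with base change [Ra, 6.2.1]. Let $n$ be the order of $B$ and $J$ the Jacobian of $X$. Put $B'=J[n]^\vee$, and let $Y'$ be the pointed $B'$-torsor corresponding to $J[n]\subset\operatorname{Pic}_{X/S}$.

The $B$-torsor $Y_U/H$ gives a homomorphism $B^\vee\to J[n]_U$. It is a monomorphism. Indeed, a character in its kernel gives, locally on the base, a unit on $Y$ that transforms by this character. That unit is constant by property 1, so the character is trivial.

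Dually, we obtain a faithfully flat map $B'_U\to B$ and a compatible map $Y'_U\to Y_U/H$. The commutative group $K=\ker(B'_U\to B)$ extends to $S$ by Corollary 4.2. Put
$$\Gamma=Q_U\times_BB'_U,\qquad T=Y_U\times_{Y_U/H}Y'_U.$$
Then $T$ is a $\Gamma$-torsor over $X_U$ and a $K$-torsor over $Y_U$. Also $H=\ker(\Gamma\to B'_U)$.

*Step 3: $\Gamma$ extends.* By property 2 and (MB), the $K$-torsor $T|_{Y_U^*}$ extends to a torsor $\bar T$ over $Y^*$. So $\bar T$ is finite flat over $X^*$ and faithfully flat over $S$. The scheme $\bar T\times_{X^*}\bar T$ is finite flat over $\bar T$, and its restriction over $U$ is $\Gamma\times_U\bar T_U$. By flat base change, $j_*\mathcal O_\Gamma$ becomes locally free on $\bar T$. Hence $\Gamma$ extends to a finite flat $S$-group $\bar\Gamma$.

*Step 4: $H$ extends.* By (H), the projection extends to $\bar\Gamma\to B'$. By (MB) on $X$, the torsor $T$ extends to a $\bar\Gamma$-torsor that induces $Y'$.

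Let $C$ be the cokernel of $\bar\Gamma_k\to B'_k$ over the residue field $k$. Then $Y'_k$ induces the trivial $C$-torsor. This says that the inclusion $C^\vee\subset J_k[n]$ is zero, so $C=0$. By the fibrewise flatness criterion, $\bar\Gamma\to B'$ is faithfully flat. Its kernel is a finite flat extension of $H$. ∎

*Proof of Theorem 5.1.* By (H), we may assume that $S$ is strictly local of dimension $\ge3$. In residue characteristic zero, $G$ is constant and the result is clear. Otherwise $S$ has mixed characteristic $(0,p)$, because its closed point is not critical.

Let $G^0$ be the identity component of $G$. The intersection of $H$ with any component of $G$ is empty or a torsor under $H\cap G^0_U$. By (MB), it is enough to extend $H\cap G^0_U$. So assume $G=G^0$.

Then $G_\eta$ is étale of $p$-power order, hence nilpotent. Let $(Z_i)$ be its upper central series and put $H_i=H_\eta Z_i$. This chain runs from $H_\eta$ to $G_\eta$, and each $H_i$ is normal in $H_{i+1}$ with commutative quotient. Shrink $U$, keeping it big, so that the closures of all the $H_i$ are flat. Lemma 5.2 and descending induction on $i$ show that they all extend. ∎

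**Proof of (a)$\Rightarrow$(b) in Theorem A.** Condition (a) passes to $S'$, so assume $S'=S$. The category $\mathcal P(X)$ has a final object and products. It remains to equalize two morphisms $(Y,G,y)\rightrightarrows(Y',G',y')$.

The scheme $X_\eta$ is integral and pointed. By Nori's theorem [No, Ch. II, Props. 1–2], the equalizer on the generic fibre is a pointed reduction $T_\eta\subset Y_\eta$ to a subgroup $H_\eta\subset G_\eta$. Choose $U$ and $H$ as in Theorem 5.1.

The reduction is a generic section of the finite morphism $Y_U/H\to X_U$. It extends because $X_U$ is normal, and gives a pointed $H$-torsor $T\subset Y_U$. By Theorem 5.1, $H$ extends to a finite flat group $\bar H$. Since $X$ is flat over $S$, the open subset $X_U$ is big in $X$. So $T$ extends to an $\bar H$-torsor $\bar T$ on $X$ by (MB).

The base point and the maps $\bar H\to G$ and $\bar T\to Y$ extend by (H). The two composites to $(Y',G',y')$ agree on the generic fibre, hence everywhere by flatness. ∎

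The implication (b)$\Rightarrow$(c) is immediate.

## 6. Counterexamples over critical rings

### 6.1. A degenerating complex

**Proposition 6.1.** *Let $R$ be a strictly henselian critical regular local ring of dimension $d\ge2$. There is a complex of commutative finite flat $R$-groups*
$$0\to\mathbb Z/p\xrightarrow{\,g\,}G_1\to G_2\to G_3\tag{8}$$
*that is exact over the punctured spectrum, and in which $g$ vanishes on the closed fibre.*

Exactness of (8) means that $g$, and the maps induced on the successive cokernels, are closed immersions. It can be checked on fibres and is an open condition on the base.

*Proof.* Let
$$\Lambda=\mathbb Z[X_1,\dots,X_d,a_1,\dots,a_d,c]\Big/\Big(p-\sum a_iX_i^p-c\prod X_i^{p-1}\Big),$$
and let $V=V(X_1,\dots,X_d)\simeq\mathbb A^{d+1}_{\mathbb F_p}$. By (2), there is a map $\operatorname{Spec}R\to\operatorname{Spec}\Lambda$ under which the inverse image of $V$ is the closed point.

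It suffices to construct, on an étale neighbourhood of each closed point of $V$, a complex (8) that is exact off $V$ and has $g=0$ on $V$. Indeed, these neighbourhoods cover $V$, and the map from $\operatorname{Spec}R$ lifts to one of them.

The required data and conditions are of finite presentation. By Artin approximation, we may therefore work over the completed strict henselization of $\Lambda$ at a closed point of $V$. This ring is regular of mixed characteristic. It has a standard presentation whose variables are the $X_i$ and translates of the $a_i$ and $c$, with
$$h=-\sum a_iX_i^p-c\prod X_i^{p-1}.$$
The ideal $I=(X_1,\dots,X_d)A$ satisfies $hI\subset I^{[p]}=\sigma^*I$. So $I$ is stable under both structure maps of the BK module $(A,1,h)$.

*Claim: every finite $A$-module $M$ with maps (3) is a quotient, compatibly with these maps, of a BK module that is free over $A$.*

Choose a surjection $u:L\to M$ with $L$ finite free, and put $L'=L\oplus\sigma^*L$. Define surjections
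$$u_0=(u,\ \varphi\circ\sigma^*u):L'\to M,\qquad u_1=(\psi\circ u,\ \sigma^*u):L'\to\sigma^*M.$$
Then $\varphi u_1=u_0\operatorname{diag}(h,1)$ and $\psi u_0=u_1\operatorname{diag}(1,h)$. The maps $u_1$ and $\sigma^*u_0$ are surjections onto $\sigma^*M$ from free modules of the same rank over a local ring. So there is an isomorphism $\theta:\sigma^*L'\to L'$ with $u_1\theta=\sigma^*u_0$. The maps
$$\varphi'=\operatorname{diag}(h,1)\,\theta,\qquad\psi'=\theta^{-1}\operatorname{diag}(1,h)$$
make $L'$ a BK module and $u_0$ a morphism. This proves the claim.

Kernels of morphisms inherit maps (3), because $\sigma$ is flat. Applying the claim to $I$ and to the successive kernels gives an exact sequence
$$M_3\to M_2\to M_1\to A\to A/I\to0,$$
where the $M_i$ are BK modules that are free over $A$. By (D3), the first four terms define a complex (8).

The map $M_1\to A$ is zero modulo $I$. So $g$ vanishes on every fibre over $V$, and hence on the reduced scheme $V$. Away from $V(I)$, the sequence of modules is locally split. So (8) is exact at all points of characteristic $p$ outside $V$, and such points exist because $d\ge2$. By openness, (8) is exact at the generic point. After inverting $p$ the groups are étale over a connected base, so (8) is exact there too. ∎

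*Example.* In characteristic $p$, one can take the Koszul complex of $x_1,\dots,x_d$, with
$$G_j=\prod_{i_1<\dots<i_j}\{y\in\mathbb G_a:\ y^p=(x_{i_1}\cdots x_{i_j})^{p-1}y\}.$$

**End of the proof of Theorem B.** Let $R$ be henselian and critical. The map $g$ of Proposition 6.1 is defined over a finite étale local extension $R'$ of $R$, with punctured spectrum $U'$. Embed $G_1$ in an abelian scheme $\mathcal B$ over $R'$ [BBM, 3.1.1]. As in the Raynaud–Gabber example, put $\mathcal B'=\mathcal B_{U'}/g(\mathbb Z/p)$.

Suppose that $\mathcal B'[p^\infty]$ extends to a $p$-divisible group $\mathcal D$. By (H), the quotient map extends to $u:\mathcal B[p^\infty]\to\mathcal D$, and so does the map $v$ with $uv=p$ and $vu=p$. Hence $u$ is an isogeny, with finite flat kernel. By (H), $g$ identifies $\mathbb Z/p$ with this kernel. That is impossible, since $g$ vanishes on the closed fibre.

The Weil restriction of $\mathcal B'$ to $U$ is an abelian scheme whose pullback to $U'$ has $\mathcal B'$ as a direct factor. So its $p$-divisible group does not extend. Thus (ii) and (iii) fail. If $d\ge3$, then (iv) fails too, because it implies (ii). ∎

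### 6.2. A smooth family of surfaces with no fundamental group scheme

We prove (c)$\Rightarrow$(a) in Theorem A. Let $s\in S$ be critical of codimension $\ge3$. Let $R$ be the strict henselization at $s$, with residue field $k$ and punctured spectrum $U$. Fix a complex (8) over $R$.

**Lemma 6.2.** *There are a smooth projective $R$-scheme $X$, with geometrically connected fibres of dimension two, and a class $\alpha\in H^2(X,\mathbb Z/p)$ such that:*

1. *$g_*\alpha=0$ in $H^2(X,G_1)$;*
2. *$\alpha|_Y\ne0$ for every torsor $Y\to X$ under a finite flat $R$-group.*

*Proof. The class.* Choose a smooth quartic $\Sigma\subset\mathbb P^3_R$ such that Frobenius is nonzero on the line $H^2(\Sigma_k,\mathcal O)$. For a quartic form $F$, this requires that the coefficient of $(t_0t_1t_2t_3)^{p-1}$ in $F^{p-1}$ be nonzero in $k$. That condition and smoothness are both nonempty open conditions, and $k$ is infinite. So $\Sigma$ exists.

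As $k$ is separably closed, Frobenius fixes a nonzero vector of $H^2(\Sigma_k,\mathcal O)$. The Artin–Schreier sequence and proper base change give a class $\alpha\in H^2(\Sigma,\mathbb Z/p)$ with nonzero image in $H^2(\Sigma_k,\mathcal O)$.

*The gerbe.* Let $\mathcal G\to\Sigma$ be the $G_1$-gerbe with class $g_*\alpha$. On $\Sigma\times G_1^\vee$, the universal character sends this class to a torsion class in $H^2(\mathbb G_m)$. By Gabber's theorem, every such class on a quasi-projective scheme over an affine scheme comes from an Azumaya algebra [CTS, Thm. 4.2.1]. So there is a vector bundle of constant positive rank on $\mathcal G\times G_1^\vee$ on which $G_1$ acts by the universal character. Its pushforward $\mathcal V$ to $\mathcal G$ is locally a multiple of the regular representation.

Let $\mathcal P$ be the bundle of lines in $\mathcal V^{\oplus3}$. Locally on $\Sigma$, it is the stack $[\mathbb P/G_1]$ with $\mathbb P$ as in (Q). The quotients $\mathbb P/G_1$ glue to a projective $\Sigma$-scheme $Z$, namely the Proj of the algebra of invariants. Its open subscheme $Z^\circ$ is smooth, has complement of codimension $\ge3$ in each fibre, and is isomorphic to an open substack of $\mathcal P$. In particular $Z^\circ$ maps to $\mathcal G$, so $g_*\alpha$ vanishes on $Z^\circ$.

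Since $g_k=0$, the gerbe $\mathcal G_k$ has a section. Pulling $\mathcal P$ back along it gives a projective bundle $P_0\to\Sigma_k$ with a finite surjective $\Sigma_k$-morphism $P_0\to Z_k$.

*The surface.* Cut $Z_k$ successively by general hypersurfaces of large degree until the dimension is two. The result is smooth and lies in $Z_k^\circ$. Lifting the equations to $R$ gives a smooth projective $X\subset Z^\circ$, which satisfies 1.

Let $P_0\supset P_1\supset\dots\supset P_r$ be the inverse images of the successive sections. They are local complete intersections, and $P_r$ is a surface mapping onto $X_k$.

The scheme $P_0$ is connected and simply connected. By the Grothendieck–Lefschetz theorem for local complete intersections of dimension $\ge3$ [SGA2, XII.3.5], so is $P_r$. In particular $X$ has geometrically connected fibres.

For $i<r$, the scheme $P_i$ is Cohen–Macaulay of dimension $\ge3$, so $H^2(P_i,\mathcal O(-n))=0$ for $n\gg0$. Choosing each degree large enough, we obtain an injection
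$$H^2(\Sigma_k,\mathcal O)=H^2(P_0,\mathcal O)\hookrightarrow H^2(P_r,\mathcal O).$$
Hence $\alpha|_{P_r}\neq0$.

Finally, let $Y\to X$ be a torsor under a finite flat group $Q$. The quotient of $Y\times_XP_r$ by $Q_k^0$ is a finite étale cover of $P_r$, hence a disjoint union of copies of $P_r$. The quotient map is a universal homeomorphism, so it preserves étale cohomology. Thus $\alpha$ is nonzero on $Y\times_XP_r$, which proves 2. ∎

Choose $x\in X(R)$, which is possible because $R$ is strictly henselian. Over $U$, put
$$H=G_1/(\mathbb Z/p)=\ker(G_2\to G_3).$$
By Lemma 6.2(1), the class $\alpha|_{X_U}$ is the coboundary of an $H$-torsor $T$ on $X_U$. Since $x^*\alpha=0$, we may subtract the pullback of $x^*T$ and assume that $T$ is pointed.

By (MB), the induced $G_2$-torsor extends to a pointed torsor $T_2$ on $X$, and $T_2$ induces the trivial pointed $G_3$-torsor. The data $X$, $x$, $G_2\to G_3$, $T_2$ and this trivialization all descend to a connected affine étale neighbourhood $S'$ of $s$.

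Suppose that the descended family has a fundamental group scheme $\Pi$. Then $T_2$ corresponds to a map $\Pi\to G_2$ whose composite with $G_2\to G_3$ is trivial. This map, and the triviality of the composite, come from a finite level of $\Pi$. Returning to $R$, we obtain a finite flat group $Q$, a pointed $Q$-torsor $Y\to X$, and a homomorphism $q:Q\to G_2$. They satisfy $q_*Y\simeq T_2$, and the composite $Q\to G_3$ is trivial.

Over $U$, the map $q$ factors through $H$. So $Y_U$ induces a pointed $H$-torsor $T'$ with the same image as $T$ in $H^1(X_U,G_2)$. The difference $T-T'$ comes from
$$H^0(X_U,G_2/H)=H^0(U,G_2/H),$$
so it is pulled back from $U$. It is also pointed, hence zero.

Therefore $T$ becomes trivial on $Y_U$, and $\alpha|_{Y_U}=0$. The complement of $Y_U$ in $Y$ has codimension $\dim R\ge3$. By (CS), $\alpha|_Y=0$. This contradicts Lemma 6.2(2), and completes the proof of Theorem A. ∎

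## 7. Proof of Theorem C

Let $X$ be obtained from $\mathbb P^1_{\mathbb Z}$ by identifying the two closed points $0,\infty\in\mathbb P^1(\mathbb F_2)$; see [Fer] for pinchings. It is integral, proper and flat over $\mathbb Z$, with generic fibre $\mathbb P^1_{\mathbb Q}$. It is projective because $\mathcal O(1)$ descends to it. Point it by the section $1$.

Take two copies of $\mathbb P^1_{\mathbb Z}$, and identify the $\mathbb F_2$-point $0$ of each with the $\mathbb F_2$-point $\infty$ of the other. The result is a connected étale double cover $Y\to X$. So $Y$ is a nontrivial $\mathbb Z/2$-torsor, which we point by the section $1$ of the first copy.

Since $1=-1$ in $\mathbb F_2$, the function equal to $1$ on the first copy and to $-1$ on the second is a regular function on $Y$. It defines a pointed map $Y\to\mu_2$ that is equivariant for
$$\iota:\mathbb Z/2\to\mu_2,\qquad1\mapsto-1.$$
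Hence $\iota_*Y$ is the trivial pointed $\mu_2$-torsor.

A fundamental group scheme $\Pi$ would therefore have a nontrivial homomorphism $\rho:\Pi\to\mathbb Z/2$ with $\iota\rho$ trivial. As $\iota_{\mathbb Q}$ is an isomorphism, $\rho_{\mathbb Q}$ is trivial. As $\Pi$ is flat over $\mathbb Z$, the map $\rho$ is then trivial, a contradiction. ∎
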